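# The algebraic index theorem for all deformation quantizations of a symplectic orbifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** The orbifold algebraic index theorem applies to Fedosov quantizations. A symplectic orbifold with strata of codimension two has further quantizations, locally modelled on rational Cherednik algebras. For arbitrary isotropy groups we construct and classify all quantizations, classify their traces, and prove a closed index formula for every trace. The new parameters enter through an exponential in the virtual cohomology ring of the inertia orbifold.

## 1. Introduction

### 1.1 Previous results

The algebraic index theorem for symplectic manifolds is due to Fedosov [F] and Nest–Tsygan [NT]. Its orbifold version was conjectured by Fedosov–Schulze–Tarkhanov [FST]. Pflaum–Posthuma–Tang proved it [PPT1] and extended it to higher cyclic cocycles [PPT2]. Li–Yang [LY] derived it from topological quantum mechanics. These results, and the classification of traces in [NPPT], concern *Fedosov quantizations*, which are given in each chart by an invariant star product.

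Twisted sectors of codimension two give further infinitesimal deformations. Dolgushev–Etingof [DE] conjectured that these are unobstructed. They have been constructed for linear quotients [EG], for cotangent bundles of complex global quotients [E], and for smooth symplectic orbifolds with isotropy $\mathbb Z_2$ (Halbout–Tang [HT]).

Two index formulas are known for such deformations. Ramadoss–Tang [RT] treat $M/\mathbb Z_2$ and the trace supported on the fixed locus, and leave the other trace open. Vitanov [V] treats the sheaves of [E] with formal parameters, and expresses trace densities on fixed loci through a trace on the transversal Cherednik algebra. To my knowledge, neither existence nor an index formula was known for a general symplectic orbifold.

### 1.2 Definitions

Let $(X,\omega)$ be an effective symplectic orbifold of dimension $2n$ with isotropy groups of bounded order. It need not be compact. Darboux charts have the form $U/G$, with $U\subset V=\mathbb C^n$, $G\subset U(n)$ and $\omega=i\sum dz_a\wedge d\bar z_a$. Let $\Pi$ be the multiple of the Poisson tensor with $\Pi(d\bar z_a,dz_b)=\delta_{ab}$. Put $\mathbb K=\mathbb C((\hbar))$.

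Fix a *full* vector bundle $\mathcal E$, meaning that each fibre contains every irreducible representation of the isotropy group. A large sum of tensor powers of $TX$ is full. Let $\mathcal R=\operatorname{End}\mathcal E$, a sheaf on the coarse space with centre $C^\infty_X$. For $X=M/G$ and $\mathcal E=\mathbb CG$ this is $C^\infty_M\rtimes G$.

A *deformation* of a Fréchet algebra $R$ is a topological $\mathbb C[[\hbar]]$-algebra $A$ with a symbol homomorphism $\sigma:A\to R$, isomorphic to $R[[\hbar]]\to R$ as a topological module. A *quantization* of $X$ is a sheaf $\mathcal A$ of topological algebras with a map $\sigma:\mathcal A\to\mathcal R$ such that $\mathcal A(U)$ is a deformation of $\mathcal R(U)$ for all small open $U$, and

$$\sigma([a,b]/\hbar)=\Pi(d\sigma a,d\sigma b)\quad\text{whenever }\sigma a,\sigma b\text{ are central}.\tag{1.1}$$

*Equivalences* are continuous isomorphisms commuting with $\sigma$. A *trace* is a $\mathbb C[[\hbar]]$-linear map from compactly supported sections to $\mathbb K$ that kills commutators. It induces an index map $K_c(X)\to\mathbb K$ on compactly supported orbifold $K$-theory.

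The inertia orbifold $IX$ is locally $(\coprod_gV^g)/G$, and $\int_{IX}$ is locally $|G|^{-1}\sum_g\int_{V^g}$. Let $N_g$ be the normal bundle of a sector. For $\xi\in K_c(X)$ put

$$\widetilde{\operatorname{ch}}(\xi)=\frac{\operatorname{ch}_g(\xi)\,\hat A(IX)\,e^{-c_1(N_g)/2}}{\operatorname{ch}_g(\Lambda_{-1}N_g^*)} .$$

This gives an isomorphism $K_c(X)\otimes\mathbb C\cong H_c^{\rm ev}(IX)$, since the delocalized Chern character does [AR].

A *reflection* is an element $s$ with $\dim_{\mathbb C}V/V^s=1$. Let $I_2X\subset IX$ be the union of the sectors of reflections. Let $J$ be the orbifold of triples $(x,s,g)$, where $s,g\in G_x$ and $s$ is a reflection. Define $\mathrm p,\mathrm m:J\to IX$ by $\mathrm p(x,s,g)=(x,g)$ and $\mathrm m(x,s,g)=(x,sg)$. For a locally constant function $\kappa$ on $I_2X$ put

$$\kappa\star\alpha=\mathrm m_*(\kappa_s\cdot\mathrm{ex}\cdot\mathrm p^*\alpha),\qquad \mathrm{ex}=\begin{cases}1&V^g\not\subset V^s,\\ c_1(N_s)&V^g\subset V^s.\end{cases}$$

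This is multiplication by $\kappa$ in the virtual orbifold cohomology ring of [LUX, GLSUX]. It raises the sum of the cohomological degree and the real codimension of the sector by $2$, so it is nilpotent.

### 1.3 Results

**Theorem A.** *Every quantization has invariants*

$$\theta\in\frac{[\omega]}{2\pi\hbar}+H^2(X;\mathbb C[[\hbar]]),\qquad\kappa\in H^0(I_2X;\mathbb C[[\hbar]]).$$

*They give a bijection from equivalence classes of quantizations onto the set of all such pairs. The Fedosov quantization with Weyl curvature $\Omega$ has $\kappa=0$ and $\theta=[\Omega]/2\pi\hbar$.*

**Theorem B.** *Let $\mathcal A$ be any quantization, with invariants $(\theta,\kappa)$. There is a canonical isomorphism $t\mapsto\operatorname{Tr}_t$ from $H^0(IX;\mathbb K)$ onto the space of traces. For every $\xi\in K_c(X)$,*

$$\boxed{\ \operatorname{ind}_t(\xi)=\int_{IX}t\,e^{\theta}\,\exp(\kappa\,\star)\,\widetilde{\operatorname{ch}}(\xi).\ }\tag{1.2}$$

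For compact $X$, the left side at a vector bundle $\xi=F$ is $\operatorname{Tr}_t(1)$ in the induced deformation of $\operatorname{End}F$.

The case $\kappa=0$, $t=1$ is the index theorem of [PPT1, LY], up to conventions. Their factor $1/m$ is built into our integral. The factor $e^{-c_1(N_g)/2}$ is not displayed there. It is the difference between Weyl and normal ordering, and is needed when $\theta$ is the Weyl curvature class. With it, $\theta=c_1(L)+c_1(X)/2$ gives Kawasaki's Riemann–Roch number of $\xi\otimes L$.

What is new is the existence of quantizations for every $\kappa$ and all isotropy groups, the fact that there are no others, and Theorem B for $\kappa\ne0$. Existence is the smooth form of the Dolgushev–Etingof conjecture studied in [HT], with parameters in $\mathbb C[[\hbar]]$. We do not treat its complex algebraic form, or higher cyclic cocycles.

The proof is $K$-theoretic, in the style of [AS]. We compute the index of Thom classes using standard modules of Cherednik algebras, and then show that Thom classes determine the index. The only index theorem we use is the following.

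**Manifold index theorem** ([F, Ch. 6], [NT]; see also [CD]). *Let $Z$ be a symplectic manifold with Fedosov connection $D=\nabla+\frac i\hbar\operatorname{ad}\gamma$. Write $\nabla^2=\frac i\hbar\operatorname{ad}R_Z$, and let $\Omega=R_Z+\nabla\gamma+\frac i\hbar\gamma^2=\omega+O(\hbar)$ be the Weyl curvature. Normalize the trace so that the Bott class at a point has index $1$. Then*

$$\operatorname{ind}(\eta)=\int_Z\operatorname{ch}(\eta)\hat A(Z)e^{[\Omega]/2\pi\hbar}\qquad(\eta\in K_c(Z)).$$

Signs correspond to $[\bar z,z]=\hbar$. The Bott class is the Koszul complex of the $z_a$.

## 2. From polynomial to smooth algebras

We first record some standard facts. Since $\mathcal R$ is fine, $\mathcal A(U)$ is $\hbar$-adically complete and torsion-free with reduction $\mathcal R(U)$, for every open $U$. A section of $\mathcal R$ lifts with support in any given neighbourhood of its support. So $\mathcal A$ has partitions of unity and is soft.

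Idempotents lift, uniquely up to conjugation (cf. [Ro]). Every bundle $F$ is a summand of some $\mathcal E^m$, so $\operatorname{Hom}(\mathcal E,F)$ lifts to a projective right $\mathcal A$-module. If $F$ is full, the endomorphisms of this module form a Morita equivalent quantization. We may therefore change $\mathcal E$ freely. On a global quotient we take $\mathcal R=C^\infty\rtimes G$, acting on sections of $F$ by $f\cdot g=g^{-1}f$.

Suppose $\xi$ is the symbol class of a bounded complex of finitely generated projective modules, exact off a compact set. Then

$$\operatorname{ind}(\xi)=\operatorname{Str}(r)\tag{2.1}$$

for any compactly supported chain endomorphism $r$ homotopic to the identity.

Now let $G\subset U(V)$ be finite, and let $W=V^*\oplus\bar V^*$ be the space of linear functions. For a reflection $s$ put $\zeta_s=\det s$, and let $\Pi_s$ be $\Pi$ composed with the projection of $W$ onto $(1-s)W$ along $W^s$. Given conjugation-invariant $\kappa_s\in\mathbb C[[\hbar]]$, the *Cherednik algebra* $H_\kappa$ is the quotient of $(TW\otimes\mathbb C[[\hbar]])\rtimes G$ by

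$$[x,y]=\hbar\Big(\Pi(x,y)-\sum_s(1-\zeta_s^{-1})\kappa_s\Pi_s(x,y)s\Big).\tag{2.2}$$

By the PBW theorem [EG, Thm 1.3], it is free over $\mathbb C[[\hbar]]$ with reduction $R_{\rm pol}=\operatorname{Sym}W\rtimes G$.

Let $R=\mathcal O\rtimes G$, where $\mathcal O$ is one of the following:

- $C^\infty(U)$, for an invariant open set $U\subset V$;
- the algebra of Taylor series of smooth functions along an open subset of $V^G$;
- $\mathbb C[[W]]$.

**Lemma 2.1.** *(a) There is a deformation $A_\kappa$ of $R$ with a homomorphism $H_\kappa\to A_\kappa$ lifting $R_{\rm pol}\to R$.*

*(b) Let $A'$ be a deformation of a Fréchet algebra $R'$, and let $\varphi:R\to R'$ be a continuous homomorphism. Every lift $H_\kappa\to A'$ of $\varphi|_{R_{\rm pol}}$ extends uniquely to a continuous lift $A_\kappa\to A'$ of $\varphi$.*

*Proof.* The Koszul complex of the elements $x\otimes1-1\otimes x$ resolves $\mathcal O$ over $\mathcal O\hat\otimes\mathcal O$, and it is split by continuous linear maps (cf. [T]). Indeed, one patches the Poincaré homotopy near the diagonal with the module-linear contraction away from it. Hence, for a Fréchet bimodule $M$, the restriction

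$$HH^*_{\rm cont}(R,M)\to HH^*(R_{\rm pol},M)$$

is bijective: both sides are computed by $(\Lambda W^*\otimes M)^G$.

(a) Suppose the product and the homomorphism exist modulo $\hbar^r$. The obstruction in $HH^3_{\rm cont}(R,R)$ to extending the product restricts to zero, because $H_\kappa$ exists. So it vanishes. The obstruction in $HH^2(R_{\rm pol},R)$ to extending the homomorphism is then removed by changing the product by a continuous cocycle.

(b) At each order, the obstruction in $HH^2_{\rm cont}(R,R')$ restricts to zero and so vanishes. The resulting extension differs from the given map by a derivation $R_{\rm pol}\to R'$. This derivation extends continuously to $R$, and we subtract it. Uniqueness follows from the density of polynomials. ∎

By (b), the algebras $A_\kappa(U)$ form a presheaf. It is a sheaf, since modulo each $\hbar^r$ it is an iterated extension of sheaves. For $\mathcal O=\mathbb C[[W]]$, the algebra $A_\kappa$ is the completion $\hat H_\kappa$ for the degrees $\deg W=1$, $\deg\hbar=2$.

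A *Darboux system* with parameter $\kappa$ in a deformation $A$ of $R$ is a homomorphism $H_\kappa\to A$ lifting $R_{\rm pol}\to R$. It gives an equivalence $A_\kappa\cong A$.

A smooth deformation $A$ with a Darboux system has a *completion* along $V^G$ or at $0$. This is a deformation $\hat A$ with a continuous homomorphism $A\to\hat A$ lifting Taylor expansion. By (b) it is unique up to unique equivalence.

## 3. Local structure

In this section the open sets are balls centred at $0$.

Let $A$ be a deformation of $R$. The separable algebra $\mathbb CG$ lifts to $A$, uniquely up to conjugation by $1+\hbar A$. Choose an equivariant linear lift $x\mapsto\hat x$ of $W$, and lift polynomials by symmetrization.

Let $\Pi'(x,y)$ be the coefficient of $1\in G$ in $\sigma([\hat x,\hat y]/\hbar)$. The bracket of two invariant polynomials $f,f'$ is central, so it equals its identity component $\Pi'(df,df')$. Invariant polynomials are dense in $\mathcal O^G$, and some $2n$ of them have nonzero Jacobian. So (1.1) is equivalent to $\Pi'=\Pi$. In particular $A_\kappa$ satisfies (1.1).

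Let $x_i$ and $e^i$ be dual bases of $W$ and $W^*$. In the graded algebra $C(A)=(\Lambda W^*\otimes A)^G$ put $\Theta=\sum e^i\otimes\hat x_i$. The relations (2.2) say

$$\Theta^2=\hbar\Pi_\kappa,\qquad\Pi_\kappa=\Pi-\sum_s(1-\zeta_s^{-1})\kappa_s\,\Pi_s\,s .$$

The element $\Pi_\kappa$ is central in $C(A)$, because $\Pi_s\wedge s\alpha=\Pi_s\wedge\alpha$ for all $\alpha\in\Lambda W^*$.

Let $d_0$ be the reduction of $[\Theta,\cdot]$ modulo $\hbar$. On $\Lambda W^*\otimes\mathcal Og$ it is the Koszul differential of the equations of $V^g$. Writing $\ell(g)$ for the real codimension of $V^g$, we get, as in [AFLS],

$$E:=H(C(R),d_0)=\Big(\bigoplus_g\Omega^{\bullet-\ell(g)}(V^g)\Big)^G .$$

Here $\Pi$ identifies forms with polyvectors, and the forms are smooth or formal according to $\mathcal O$.

The *standard representative* of a form is its pullback under the orthogonal projection $V\to V^g$, multiplied by the normal volume element $\mathrm{vol}_g$ and by $g$. The class $[\alpha]$ of a cocycle is obtained by restricting its $g$-component to $V^g$ and keeping the part divisible by $\mathrm{vol}_g$. This operation makes sense on all cochains and kills coboundaries.

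**Lemma 3.1.** *Suppose $\sigma(\Theta^2/\hbar)=\Pi+\sum_sf_s\Pi_s s$ with $f_s\in\mathcal O$. For $\alpha\in E$, let $\hat\alpha$ lift its standard representative, and put $\beta\alpha=[\sigma([\Theta,\hat\alpha]/\hbar)]$. Then $\beta$ is the de Rham differential plus an operator that raises $\ell$ by $2$.*

*Proof.* Changing the lift adds a coboundary, so $\beta$ is well defined and continuous. We may therefore take $\alpha$ polynomial, with symmetrized lift $\sum\hat\alpha_gg$.

Because of the factor $\mathrm{vol}_g$, only the $x_i\in W^g$ contribute to $[\Theta,\hat\alpha_gg]$, and these commute with $g$. Expanding $[\hat x_i,\hat\alpha_g]g$ modulo $\hbar^2$ gives the de Rham differential, together with terms on group elements $sg$ for which $\Pi_s|_{W^g}\neq0$.

For such $s$, the complex line $(1-s)V$ is not contained in $(1-g)V$, so they meet trivially. If $sgv=v$, then $(g-1)v=(s^{-1}-1)v$, and both sides must vanish. Hence $V^{sg}=V^s\cap V^g$ and $\ell(sg)=\ell(g)+2$. ∎

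We draw two consequences. First, $E^1$ involves only $g=1$. So

$$\text{each }f\in\mathcal O^G\text{ has an invariant lift }\hat f\text{ with }\sigma([\Theta,\hat f]/\hbar)=df.\tag{3.1}$$

Second, suppose the $f_s$ are constant. Then $[\Theta,\cdot]^2\equiv0$ modulo $\hbar^2$, so $\beta$ can be computed from any cocycle representative. Moreover $\beta$ depends only on the relations modulo $\hbar^2$. It is therefore the Bockstein operator of a complex $C(A_\kappa)$, and $\beta^2=0$. The Poincaré lemma now gives

$$\ker(\beta|_{E^2})=\beta E^1+\Big\{\sum_s k_s\Pi_ss:\ k_s\text{ invariant constants}\Big\}.\tag{3.2}$$

Let $\mathfrak g=\{a\in A:\sigma a\text{ is central}\}$. This Lie algebra is pronilpotent for the filtration $\mathfrak g\supset\hbar A\supset\hbar^2A\supset\cdots$. Write $\exp\mathfrak g$ for its Baker–Campbell–Hausdorff group.

**Proposition 3.2.** *Suppose $A$ satisfies (1.1). Then $A$ has a Darboux system. Any two have the same parameter and differ by $e^{\operatorname{ad}a}$ with $a\in\mathfrak g$. The group of self-equivalences of $A$ is $\exp\mathfrak g/\mathbb C[[\hbar]]$.*

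*Proof.* *Existence.* Write $\Theta^2=\hbar\varepsilon$, so that $[\Theta,\varepsilon]=0$. After changing $\Theta$ by $O(\hbar)$, the cocycle $\sigma\varepsilon$ is a standard representative $\Pi+\sum f_s\Pi_ss$. Using $\varepsilon$ as its lift gives $\beta[\sigma\varepsilon]=0$. Since $\beta\Pi=0$, the components with $\ell=2$ read $df_s=0$.

Thus $\Theta^2=\hbar\Pi_\kappa+\hbar^{r+1}\varepsilon$ for some $\kappa$, a new $\varepsilon$, and $r=1$. Suppose this holds for some $r\ge1$. Again $[\Theta,\varepsilon]=0$, so (3.2) gives

$$\sigma\varepsilon=\sigma([\Theta,\hat\eta]/\hbar)+\sum k_s\Pi_ss$$

for a suitable lift $\hat\eta$ of an invariant one-form $\eta$. We have $\hat\eta^2=O(\hbar)$. Replace $\Theta$ by $\Theta-\hbar^r\hat\eta$, and absorb the terms $\hbar^rk_s$ into $\kappa$. This raises $r$ by one, and the process converges.

*Uniqueness.* After conjugation the two systems have the same lift of $G$. Suppose $\Theta'=\Theta+\hbar^r\hat\eta$ with $r\ge1$. Then

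$$\hbar(\Pi_{\kappa'}-\Pi_\kappa)=\hbar^r[\Theta,\hat\eta]+\hbar^{2r}\hat\eta^2 .$$

No nonzero $\sum k_s\Pi_ss$ is a coboundary. So the terms of order at most $\hbar^r$ give $\kappa'\equiv\kappa\bmod\hbar^r$ and $d_0\eta=0$, where $\eta=\sigma\hat\eta$.

Conjugating $\Theta'$ by an invariant element $e^{\hbar^rb}$, we may assume that $\eta$ is a one-form. The identity component at order $\hbar^{r+1}$ then gives $d\eta=0$, so $\eta=df$ with $f$ invariant. By (3.1), applying $\exp(\hbar^{r-1}\operatorname{ad}\hat f)$ makes $\Theta'\equiv\Theta\bmod\hbar^{r+1}$. In the limit $\Theta'=\Theta$ and $\kappa'=\kappa$.

*Self-equivalences.* An equivalence is determined by its effect on a Darboux system. By (1.1), a central element has constant symbol. By induction on the order in $\hbar$, the centre is $\mathbb C[[\hbar]]$. ∎

Taking logarithms, the last assertion says that the centre is $\mathbb C[[\hbar]]$ and that $\hbar$ kills the continuous outer derivations. So it is Morita invariant and holds for every full $\mathcal E$.

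**Lemma 3.3.** *Let $H_{\kappa'}\to\hat H_\kappa$ be a homomorphism whose reduction is pullback by an equivariant formal symplectomorphism $\varphi$ of $(V,0)$. Then $\kappa'=\kappa$.*

*Proof.* By Proposition 3.2 it suffices to lift $\varphi$ to an automorphism of $\hat H_\kappa$. Its linear part preserves $\Pi$ and each $\Pi_s$, so it lifts.

The remainder is a convergent product of exponentials of Hamiltonian vector fields of homogeneous invariant polynomials $f$, of degrees $3,4,\dots$. The lift $\hat f$ in (3.1) can be chosen in filtration degree $\deg f$. Then $\hbar^{-1}\operatorname{ad}\hat f$ lifts $\Pi(df,d\,\cdot)$ and raises the filtration by $\deg f-2$. Its exponential converges and gives the lift. ∎

**Proposition 3.4.** *The parameters of the local Darboux systems of a quantization define a locally constant function $\kappa$ on $I_2X$. Quantizations with the same $\kappa$ are locally equivalent.*

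*Proof.* By Lemma 3.3, applied to the completion at $x$, the parameter at $x$ does not depend on the chart centred at $x$. It remains to show that $A_\kappa$ has parameter $\kappa|_{G'}$ at a point $x\in V$ with stabilizer $G'$. We use the argument of Bezrukavnikov–Etingof [BE].

Let $z_s$ be a linear equation of $V^s$. Choose a ball $U'$ around $x$ whose distinct translates are disjoint, and on which $z_s\ne0$ for $s\notin G'$. The algebra $H_\kappa$ acts faithfully on $\operatorname{Hol}(GU')[[\hbar]]$ by the Dunkl operators [EG, §4]

$$\bar z_a\mapsto\hbar\partial_a-\hbar\sum_s\kappa_s\frac{\partial_az_s}{z_s}(1-s).$$

Identify this space with $[G:G']$ copies of $\operatorname{Hol}(U')[[\hbar]]$. The generators become matrices over the Cherednik algebra of $(G',\kappa|_{G'})$, with the $z_s$ for $s\notin G'$ inverted. This localized algebra maps to $A_{\kappa|G'}(U')$.

By Lemma 2.1 we obtain an equivalence $A_\kappa(GU')\cong\operatorname{Mat}_{[G:G']}A_{\kappa|G'}(U')$. Finally, translation by $x\in V^{G'}$ preserves the relations for $G'$. ∎

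## 4. Traces

Traces form a sheaf, by partitions of unity.

**Lemma 4.1.** *In a Darboux ball, every commutator $[a,b]$ is a sum of commutators $[y,b_y]$ with $y\in\{\hat x_i\}\cup G$. Modulo each power of $\hbar$, the support of $b_y$ lies in that of $b$.*

*Proof.* The kernel of the multiplication $A\hat\otimes_{\mathbb C[[\hbar]]}A\to A$ is the sum of the images of the maps $u\otimes v\mapsto uy\otimes v-u\otimes yv$. Modulo $\hbar$ this is Hadamard's lemma, and it follows in general by completeness. Write $a\otimes1-1\otimes a$ as such a sum and apply the continuous map $u\otimes v\mapsto vbu$. ∎

**Proposition 4.2.** *There is a unique isomorphism of sheaves $t\mapsto\operatorname{Tr}_t$, from locally constant $\mathbb K$-valued functions on $IX$ to traces, such that $\operatorname{ind}_t(\xi)=\int_{IX}t\,\widetilde{\operatorname{ch}}(\xi)$ for classes $\xi$ supported in a small Darboux ball.*

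*Proof.* For a ball $U$, the group $K_c(U/G)$ is free on the classes $\mathrm{Bott}\otimes\rho$, with $\rho$ irreducible. The required identity is

$$\operatorname{ind}_t(\mathrm{Bott}\otimes\rho)=\frac1{|G|}\sum_gt(g)\chi_\rho(g).\tag{4.1}$$

So it suffices to show that $\operatorname{Tr}\mapsto(\operatorname{ind}(\mathrm{Bott}\otimes\rho))_\rho$ is bijective. Compatibility with restriction is then automatic. Let $k(G)$ be the number of conjugacy classes.

*There are $k(G)$ independent traces.* Let $A^\circ$ consist of the sections over $U$ that have compact support modulo each power of $\hbar$. The complex $(C(A^\circ),[\Theta,\cdot])$ is complete and torsion-free. Its reduction has cohomology $E_c$, the compactly supported part of $E$, and its Bockstein operator is the restriction of $\beta$.

By Lemma 3.1 and the compactly supported Poincaré lemma, $H(E_c,\beta)$ lies in degree $2n$ and has dimension $k(G)$. It is spanned by any choice of top forms on the $V^g$ with nonzero integral, one for each conjugacy class.

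By the homological perturbation lemma, $C(A^\circ)$ is homotopy equivalent to $(E_c[[\hbar]],\hbar d')$ with $d'\equiv\beta\bmod\hbar$. By the same lemma, $(E_c[[\hbar]],d')$ is homotopy equivalent to $\mathbb C[[\hbar]]^{k(G)}$ in degree $2n$. Therefore

$$H^{2n}(C(A^\circ))=A^\circ/([W,A^\circ]+[G,A^\circ])$$

is free of rank $k(G)$ modulo torsion. By Lemma 4.1, the traces on $A^\circ$ form a space of dimension $k(G)$. They are $\hbar$-adically continuous, so they remain independent on compactly supported sections.

*Injectivity.* Suppose $\operatorname{Tr}$ has zero index on $K_c(U/G)$. It suffices to show that it vanishes on each smaller concentric ball, so we may assume that it is defined on $A^\circ$. If $G=1$, the dimension count makes it a multiple of the Moyal trace. That trace has index $1$ on the Bott class, so $\operatorname{Tr}=0$.

In general, induction on $|G|$ shows that $\operatorname{Tr}$ vanishes off $V_0=V^G$. It therefore extends to sections whose support meets $V_0$ in a compact set. By Lemma 2.1, the Moyal algebra of $U\cap V_0$ maps to $A$ and commutes with $G$. So $b\mapsto\operatorname{Tr}(bg)$ is $u_g$ times the Moyal trace, for a class function $u$.

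Write $V=V_0\oplus V_1$. With this support condition, the Koszul complex of $V_1$ has the class of $\Lambda_{-1}V_1^*$. Hence

$$\operatorname{ind}(\mathrm{Bott}\otimes\rho)=\frac1{|G|}\sum_gu_g\,\chi_\rho(g)\det(1-g^{-1}|V_1).\tag{4.2}$$

It follows that $u_g=0$ whenever $V^g=V_0$.

Suppose $\operatorname{Tr}\ne0$, and rescale it to have image $\mathbb C[[\hbar]]$. Its reduction is then a nonzero functional on $H^{2n}(E_c,\beta)$. If $V^g=V_0$, it kills the corresponding spanning form, because $u_g=0$. If $V^g\ne V_0$, it also does so, because that form can be chosen with support off $V_0$. This is a contradiction. ∎

**Products with balls.** Let $\mathbb D\subset\mathbb C^k$ be a standard ball. The Moyal product on $C^\infty(\mathbb D,\mathcal A)$ defines a quantization of $X\times\mathbb D$ with the same $\kappa$. Composing the Moyal trace over $\mathbb D$ with $\operatorname{Tr}_t$ gives a trace, by Lemma 4.1. By (2.1), applied to a tensor product of complexes, its index on $\xi\boxtimes\mathrm{Bott}$ is $\operatorname{ind}_t(\xi)$. In particular this trace has the same parameter $t$.

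## 5. Gluing and Fedosov models

**Lemma 5.1.** *Fix $\mathcal E$ and $\kappa$. There is a class $o\in H^3(X;\mathbb C[[\hbar]])$ that vanishes if and only if a quantization with parameter $\kappa$ exists. If it vanishes, the equivalence classes of such quantizations form a torsor under $H^2(X;\mathbb C[[\hbar]])$.*

*The same holds on the formal neighbourhood of a stratum. The class $o$ and the action commute with open restriction, products with balls, and completion.*

*Proof.* We follow Deligne [D]. By §3 and paracompactness, there is a cover with local quantizations, equivalences $\varphi_{ij}$, and elements $a_{ijk}\in\exp\mathfrak g$ such that $\varphi_{ij}\varphi_{jk}=\operatorname{Ad}(a_{ijk})\varphi_{ik}$. Then

$$a_{ijk}\,a_{ikl}=z_{ijkl}\,\varphi_{ij}(a_{jkl})\,a_{ijl},$$

where $z$ is a Čech cocycle with values in the centre $\mathbb C[[\hbar]]$. Its class $o$ is independent of the choices. It is zero if a global quantization exists.

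If $o=0$, change the $a_{ijk}$ by constants so that $z$ is trivial. The leading term of $(a_{ijk})$ is then an ordinary cocycle in a graded piece of $\mathfrak g$. These pieces are the fine sheaves $C^\infty_X$ and $\mathcal R$, so the leading term is a coboundary on the same cover. Remove it by modifying the $\varphi_{ij}$ by elements of $\exp\mathfrak g$. In the limit the $\varphi_{ij}$ glue.

Given one quantization, the others are classified by $H^1(X,\exp\mathfrak g/\mathbb C[[\hbar]])$. The connecting map to $H^2(X;\mathbb C[[\hbar]])$ is surjective: run the same procedure from $\varphi_{ij}=1$ and a constant cocycle $a_{ijk}$. These difference classes are additive. A zero class comes from $H^1(X,\exp\mathfrak g)$, which is trivial by the same induction on the filtration.

Restriction, products and completion carry all these data along without changing the constant cocycles. ∎

The action also commutes with changing $\mathcal E$, since passing to matrices and corners preserves the constant cocycles.

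**Split models.** Let $Z$ be a connected symplectic manifold with Hermitian line bundles $L_j$. Let $V=\bigoplus V_j$ be a faithful unitary $G$-module with $V^G=0$, and put $N=\bigoplus L_j\otimes V_j$. A *split model* is an orbifold $X=\tilde X/G$, where $\tilde X$ is an invariant neighbourhood of the zero section of $N$, with an invariant symplectic form equal to $\omega_Z\oplus\omega_N$ along $Z$.

We quantize its formal neighbourhood by Fedosov's method with Cherednik fibres, as in [HT, V]. Let $S_j$ be the set of reflections with $(1-s)V\subset V_j$. Using unitary coordinates $z_a$ on $V_j$, put

$$\mu_j=\sum_az_a\bar z_a+\hbar\Big(\tfrac12\dim V_j-\sum_{s\in S_j}\kappa_ss\Big)\in H_\kappa .$$

We have $sz_ss^{-1}=\zeta_s^{-1}z_s$. So (2.2) gives, for $b\in V_l^*$,

$$[\mu_j,b]=\hbar\delta_{jl}b,\qquad[\mu_j,\bar b]=-\hbar\delta_{jl}\bar b.\tag{5.1}$$

The $\mu_j$ commute with each other and with $G$.

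Let $\mathcal W$ be the bundle over $Z$ whose fibre is the completed tensor product of the formal Weyl algebra of $TZ$, with variables $y$, and $\hat H_\kappa$. Choose a symplectic connection on $Z$ and unitary connections on the $L_j$, with Chern forms $F_j$. By (5.1), on $\mathcal W$ we have

$$\nabla^2=\tfrac i\hbar\operatorname{ad}\Big(R_Z+2\pi\sum F_j\mu_j\Big).$$

Let $\Omega=\omega_Z+O(\hbar)$ be closed. Apply Fedosov's recursion [F, Ch. 5], treating the $\mu_j$ as central parameters of degree $2$. It gives a one-form $\gamma(y,\mu)$ with

$$R_Z+\nabla\gamma+\tfrac i\hbar\gamma^2=\Omega-2\pi\sum F_j\mu_j .\tag{5.2}$$

Since $\gamma$ is central modulo $\hbar$, the operator $D=\nabla+\frac i\hbar\operatorname{ad}\gamma$ is defined on $\mathcal W$. By (5.2) it is flat. Its lowest-degree term is the usual Koszul differential in $y$, so flat sections correspond bijectively to their values at $y=0$. Let $\mathcal F_\Omega$ be the sheaf of flat sections.

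Modulo $\hbar$, the connection $D$ does not depend on $\kappa$ or on the choice of $\Omega$. Evaluation at $y=0$ identifies $\mathcal F_\Omega/\hbar$ with $\hat{\mathcal O}\rtimes G$, where $\hat{\mathcal O}$ is the sheaf of Taylor series along $Z\subset N$.

The fibrewise Poisson bracket gives an invariant formal symplectic form equal to $\omega_Z\oplus\omega_N$ along $Z$. By Moser's argument, it is carried to the form of $\tilde X$ by an equivariant formal diffeomorphism that is the identity to first order along $Z$. By Borel's lemma we may change the tubular neighbourhood so that this diffeomorphism is the identity. We also shrink $\tilde X$ to a disc bundle.

**Proposition 5.2.** *$\mathcal F_\Omega$ is a quantization of the formal neighbourhood of $Z$, with parameter $\kappa$. After rescaling the action in Lemma 5.1 by a universal nonzero constant, $\mathcal F_{\Omega+2\pi\hbar\Xi}$ is the translate of $\mathcal F_\Omega$ by $[\Xi]$. Hence the completion of any quantization with parameter $\kappa$ is equivalent to some $\mathcal F_\Omega$.*

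*Proof.* Evaluate a local Darboux system of $\mathcal F_\Omega$ in a fibre of $\mathcal W$. That fibre is the completed Cherednik algebra of $T_zZ\oplus V$, so Lemma 3.3 shows that the parameter is $\kappa$.

Let $\gamma'$ correspond to $\Omega+2\pi\hbar\Xi$, and put $b=\frac i\hbar(\gamma'-\gamma)$. Then $Db+b^2=2\pi i\,\Xi$. On a good cover write $\Xi=d\lambda_k$ and $\lambda_k-\lambda_l=df_{kl}$. Fedosov's recursion solves

$$Dw_k=w_k(b-2\pi i\lambda_k),\qquad w_k|_{y=0}=1,$$

with $w_k$ a series in $y,\mu,\hbar$. Conjugation by $w_k$ is a local equivalence from the new sheaf to $\mathcal F_\Omega$.

The transition maps are induced by the flat sections $2\pi if_{kl}+\log(w_kw_l^{-1})$ of $\mathfrak g$. Their coboundary is $2\pi i(f_{kl}+f_{lm}+f_{mk})$. Up to a universal sign, this represents $2\pi i[\Xi]$. ∎

## 6. The index of a Thom class

In a split model, call the image of the Gysin map $i_*:H_c^*(I[Z/G])\to H_c^*(IX)$ the space of *Thom classes*.

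Let $\eta\in K_c(Z)$, and let $\rho$ be an irreducible representation of $G$. Write $i_!(\eta\otimes\rho)$ for the class of the Koszul complex $\eta\otimes\rho\otimes\Lambda N^*$. The usual formula for its Chern character gives

$$\widetilde{\operatorname{ch}}(i_!(\eta\otimes\rho))_g=\chi_\rho(g)\,i_*\big(\operatorname{ch}(\eta)\hat A(Z)e^{-c_1(N)/2}\big).\tag{6.1}$$

These classes span the even Thom classes.

**Proposition 6.1.** *Let $\mathcal A$ be a quantization of a split model, with completion $\mathcal F_\Omega$. Then (1.2) holds for $\xi=i_!(\eta\otimes\rho)$, with $[\Omega]/2\pi\hbar$ in place of $\theta$.*

*Proof.* Let $k_j$ be the scalar by which the central element $\sum_{s\in S_j}\kappa_ss^{-1}$ acts on $\rho$. Put

$$\lambda_j=\tfrac12\dim V_j-k_j,\qquad u=\frac1{|G|}\sum_gt(g)\chi_\rho(g).$$

We show that both sides equal

$$u\int_Z\operatorname{ch}(\eta)\hat A(Z)\exp\Big(\frac{[\Omega]}{2\pi\hbar}-\sum_j\lambda_jc_1(L_j)\Big).\tag{6.2}$$

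*The right side.* Let $s\in S_j$, and consider a class $i_*a$ on the fixed subbundle $N^g$. If $V^g\subset V^s$, the excess class contributes a factor $c_1(L_j)$. Otherwise $N^s\cap N^g$ has normal bundle $L_j$ in $N^g$, and restricting the Thom class contributes the same factor. In both cases the contribution to the sector $sg$ is $\kappa_s\,i_*(c_1(L_j)a)$.

Also $\sum_{s\in S_j}\kappa_s\chi_\rho(s^{-1}h)=k_j\chi_\rho(h)$. So $\kappa\star$ acts on (6.1) as multiplication by $\sum k_jc_1(L_j)$. This gives (6.2).

*A bimodule.* Put $\gamma_\rho=\gamma(y,\hbar\lambda)$. By (5.2), it defines a Fedosov quantization $\mathcal B$ of the manifold $Z$, with Weyl curvature $\Omega-2\pi\hbar\sum\lambda_jF_j$.

Let $\mathcal J=V^*\mathcal W$ be the right ideal generated by the holomorphic normal coordinates. By PBW, $\mathcal W/\mathcal J$ has no $\hbar$-torsion. Left multiplication by $G$, by the $y$'s and, by (5.1), by the $\mu_j$ preserves $\mathcal J$.

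On the bundle of standard modules $\rho\otimes_G(\mathcal W/\mathcal J)$, the element $\mu_j$ acts from the left as $\hbar\lambda_j$. So $D$ descends to the flat connection

$$m\mapsto\nabla m+\tfrac i\hbar(\gamma_\rho m-m\gamma).$$

Its flat sections form a $(\mathcal B,\mathcal F_\Omega)$-bimodule $\mathcal M$, and hence a $(\mathcal B,\mathcal A)$-bimodule. Evaluation at $y=0$ shows that $\mathcal M$ is $\hbar$-adically complete and torsion-free, with $\mathcal M/\hbar=\rho\otimes\hat{\mathcal O}/(z)$.

*Resolutions.* The smooth Koszul complex $\mathrm{Kos}=\rho\otimes\Lambda N^*$ on $\tilde X$ resolves $\mathcal M/\hbar$. Indeed, its Taylor completion does, and on sections vanishing to infinite order along $Z$ it is contracted using $\bar z_a/|z|^2$.

Let $P$ be a finitely generated projective right $\mathcal B(Z)$-module. The resolution $\sigma(P)\otimes\mathrm{Kos}$ lifts to a resolution $Q(P)\to P\otimes_{\mathcal B}\mathcal M$ by finitely generated projective $\mathcal A$-modules. To construct it, lift the first surjection. Its kernel is again complete and torsion-free, with the classical kernel as its reduction, so we can repeat.

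Every map $f:P\to P'$ lifts to a chain map $Q(f)$, unique up to homotopy. If $f$ has compact support, the lift and the homotopy can be taken with compact support. This is because

$$\mathcal Hom(Q(P),Q(P'))\to\mathcal Hom(Q(P),P'\otimes_{\mathcal B}\mathcal M)$$

is a quasi-isomorphism of bounded complexes of soft sheaves.

Hence $\operatorname{Tr}'(b)=\operatorname{Str}_tQ(b)$ is a trace on $\mathcal B$. By cyclicity, $\operatorname{Str}_tQ(f)=\operatorname{Tr}'(f)$ for every compactly supported endomorphism $f$ of any $P$.

*The left side.* Represent $\eta$ by a map $\partial:P_1\to P_0$ that is invertible off a compact set. Choose a compactly supported chain endomorphism $(r_1,r_0)$ homotopic to the identity. The symbol of $Q(\partial)$ is homotopic to $\sigma(\partial)\otimes1$, so the cone of $Q(\partial)$ has symbol class $i_!(\eta\otimes\rho)$.

The maps $Q(r_1)$ and $Q(r_0)$, together with a compactly supported homotopy, form a triangular endomorphism of this cone. It covers $(r_1,r_0)\otimes1$, so it is homotopic to the identity. By (2.1),

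$$\operatorname{ind}_t(i_!(\eta\otimes\rho))=\operatorname{Tr}'(r_0)-\operatorname{Tr}'(r_1)=\operatorname{ind}_{\operatorname{Tr}'}(\eta).$$

By Proposition 4.2 for $Z$, the trace $\operatorname{Tr}'$ is a constant multiple of the normalized trace. Taking $\eta=\mathrm{Bott}$ and using (4.1) shows that the constant is $u$. The manifold index theorem for $\mathcal B$ now gives (6.2). ∎

## 7. Reduction to Thom classes

The next lemma adapts the Euler class argument of Atiyah–Bott [AB] and the restriction method of Rimányi [Ri].

A *decoration* of $X$ consists of a full bundle and a list of cohomology classes on $IX$, with coefficients in complex vector spaces. It may also include a quantization, once we know that quantizations exist for all parameters. Decorations restrict to open sets and pass to products with balls.

**Lemma 7.1.** *Suppose that for each decorated symplectic orbifold $X$ we are given a linear map $\Phi_X$ from $H_c^*(IX)$ to a fixed vector space, invariant under isomorphisms and equivalences. Assume:*

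1. *$\Phi$ commutes with extension by zero from open subsets;*
2. *$\Phi_{X\times\mathbb D}(\alpha\times[\mathrm{pt}])=\Phi_X(\alpha)$;*
3. *$\Phi$ vanishes on the Thom classes of split models.*

*Then $\Phi=0$.*

*Proof.* **Step 1: Thom classes of closed strata.** Let $Z\subset X$ be a closed connected stratum, with isotropy $G$ and normal representation $V$. We show that $\Phi$ kills $i_*H_c^*(IZ)$.

Let $\Gamma$ be the normalizer of $G$ in $U(V)$. Let $\mathrm{Fr}$ be the manifold of unitary normal frames that identify the isotropy group with $G$. It is a principal $\Gamma/G$-bundle over the coarse space $|Z|$, and the normal bundle is $[(\mathrm{Fr}\times V)/\Gamma]$.

Decompose $V=\bigoplus V_j$ into irreducibles. The scalars on the $V_j$ form a maximal torus $\mathbb T$ of $\Gamma$. By the splitting principle, the map

$$H^*(IZ)=H^*_\Gamma(\mathrm{Fr}\times G)\to H^*_{\mathbb T}(\mathrm{Fr}\times G)$$

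is injective, where $\Gamma$ acts on $G$ by conjugation. Let $\Sigma$ be a product of spheres of high dimension on which $\mathbb T$ acts freely, and put $S=(\mathrm{Fr}\times\Sigma)/\mathbb T$. Then $S\times G\to|IZ|$ is surjective on homology.

Embed $S$ as a closed submanifold of a ball $\mathbb D$, and hence, by the graph of $S\to|Z|$, in $|Z|\times\mathbb D$. Let $Z_1$ be a tubular neighbourhood of the image. Over $Z_1\simeq S$ the frame bundle is induced from a $\mathbb T$-bundle. So $X\times\mathbb D$ is a split model near each component of $Z_1$.

By Poincaré duality, $H_c^*(I[Z_1/G])\to H_c^*(I(Z\times\mathbb D))$ is surjective. Assumptions 1–3 now give the claim.

**Step 2: induction on the largest isotropy order $m$.** Let $Z$ be the set of points with isotropy of order $m$. It is a disjoint union of closed strata. If $m=1$, Step 1 finishes the proof.

By the symplectic neighbourhood theorem, $Z$ has a tubular neighbourhood $\nu$ on which scalar rotation of the normal bundle $N$ is Hamiltonian. Its moment map $\mu$ vanishes on $Z$. Put $k=n(n+1)$ and

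$$Y=\nu\times_{S^1}S^{2k+1}\to\mathbb{CP}^k .$$

Choose a connection on the Hopf bundle that is trivial near the closure of a Darboux ball $\mathbb D\subset\mathbb{CP}^k$. After shrinking $\nu$ so that $|\mu|$ is small, minimal coupling makes $Y$ symplectic. Its form is the product form over $\mathbb D$. Glue:

$$X'=(X\times\mathbb D)\cup_{\nu\times\mathbb D}Y .$$

This is a symplectic orbifold. It is Hausdorff: over a neighbourhood of $\bar{\mathbb D}$ it is an open subset of a product with $X$, and off $\bar{\mathbb D}$ it agrees with $Y$. Its points with isotropy of order $m$ form $Z'=Z\times\mathbb{CP}^k$, with normal bundle $N\otimes\mathcal O(\pm1)$.

The space $Y$ retracts to $Z\times\mathbb{CP}^k$, and $\nu\times\mathbb D$ retracts to $Z$. Hence the full bundle extends from $X\times\mathbb D$ to $X'$. Cohomology classes extend too, by Mayer–Vietoris. To extend a quantization, take any quantization of $X'$ with the extended parameter. The difference class on $X\times\mathbb D$ extends to $X'$, and we translate by it, using Lemma 5.1.

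Let $\alpha\in H_c^*(IX)$, and put $\alpha'=\alpha\times[\mathrm{pt}]\in H_c^*(IX')$. Its restriction to $IZ'$ is $\alpha|_{IZ}\,x^k$, where $x$ is the hyperplane class.

On each component, the Euler class of $IZ'\subset IX'$ has the form $e=(\pm x)^r+e'$. Here $r\le n$, and $e'$ lies in the ideal generated by $H^{\ge2}(IZ)$. So $(e')^{n+1}=0$, and $e$ divides $x^{r(n+1)}$ and hence $x^k$.

Write $\alpha'|_{IZ'}=e\,a$ with $a\in H_c^*(IZ')$. Then $\alpha'-i_*a$ restricts to zero on $IZ'$, so it comes from $H_c^*(I(X'\setminus Z'))$. It is killed by $\Phi$ by induction, and $i_*a$ is killed by Step 1. Therefore $\Phi_X(\alpha)=\Phi_{X'}(\alpha')=0$. ∎

**Corollary 7.2.** *Suppose a cohomology class on $X$ is attached to each decorated $X$, compatibly with open restriction and products with balls. If it restricts to zero on $Z$ in every split model, then it is zero.*

*Proof.* Let $\Phi_X(\alpha)$ be the integral of this class against the untwisted component of $\alpha$. Apply Lemma 7.1 and Poincaré duality. ∎

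## 8. Proofs of Theorems A and B

**Existence.** Use the decoration $(\mathcal E,\kappa)$. In a split model, the obstruction $o$ of Lemma 5.1 restricts to zero on $Z$, by Proposition 5.2. Corollary 7.2 gives $o=0$. So quantizations exist for all parameters, and from now on decorations may include them.

**The class $\theta$.** Let $\mathbf 1$ be the characteristic function of the untwisted sector. Regard $H_c^{2n-2}(X)$ as a subspace of $H_c^{\rm ev}(IX)$. By Poincaré duality there is a unique $\theta\in H^2(X;\mathbb K)$ with

$$\operatorname{ind}_{\mathbf 1}\big(\widetilde{\operatorname{ch}}^{-1}\alpha\big)=\int_X\theta\,\alpha\qquad(\alpha\in H_c^{2n-2}(X)).$$

It has two properties.

1. It commutes with open restriction and with products with balls, by §4.
2. In a split model with completion $\mathcal F_\Omega$, we have $\theta|_Z=[\Omega]/2\pi\hbar$.

For the second, apply Proposition 6.1 to an untwisted Thom class $\alpha$ of degree $2n-2$. The class $\kappa\star\alpha$ has no untwisted component, and $\kappa\star\kappa\star\alpha=0$ for degree reasons. So the index is $\int[\Omega]\alpha/2\pi\hbar$.

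By Corollary 7.2, these two properties characterize $\theta$ without reference to traces.

**Theorem B.** The classification of traces is Proposition 4.2. On even classes, let $\Phi_X$ be the difference of the two sides of (1.2), transported by $\widetilde{\operatorname{ch}}$. On odd classes let it be zero.

The first two assumptions of Lemma 7.1 hold by §4 and the first property of $\theta$. The third holds by Proposition 6.1 and the second property. So $\Phi=0$. ∎

**Theorem A.** Write $\mathcal A^a$ for the translate of $\mathcal A$ by $a\in H^2(X;\mathbb C[[\hbar]])$. Consider the classes

$$\theta(\mathcal A)-\frac{[\omega]}{2\pi\hbar}\in H^2(X;\mathbb K/\mathbb C[[\hbar]]),\qquad\theta(\mathcal A^a)-\theta(\mathcal A)-a\in H^2(X;\mathbb K).$$

Both vanish on $Z$ in split models, by Proposition 5.2 and the second property of $\theta$. By Corollary 7.2 they vanish. So for fixed $\kappa$, the map $\theta$ is a map of nonempty torsors to $[\omega]/2\pi\hbar+H^2(X;\mathbb C[[\hbar]])$. It is therefore bijective.

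A Fedosov quantization is locally equivariantly equivalent to the Moyal product, so it has $\kappa=0$. Its equivalence class is determined by $[\Omega]$.

On a split model $\tilde X/G$ it is the crossed product of a Fedosov quantization of $\tilde X$, and $\operatorname{Tr}_{\mathbf 1}(\sum a_gg)=\operatorname{Tr}_{\tilde X}(a_1)$. The manifold index theorem gives $\theta=[\Omega]/2\pi\hbar$ there. Corollary 7.2, with the decoration $[\Omega]-[\omega]$, gives this in general. ∎

## 9. Examples

**The trace with $t=1$.** Let $D_\kappa\in H^2(X;\mathbb C[[\hbar]])$ be the pushforward of $\kappa$ along $I_2X\to X$. The excess intersection formula gives $\int_{IX}\kappa\star\alpha=\int_{IX}D_\kappa\,\alpha$. Hence

$$\operatorname{ind}_{t=1}(\xi)=\int_{IX}e^{\theta+D_\kappa}\,\widetilde{\operatorname{ch}}(\xi).$$

For this trace, the new parameters only shift the characteristic class. In general they mix the sectors.

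**Both traces for $\mathbb Z_2$.** Let $X=M/\mathbb Z_2$, with $M$ compact and fixed locus $Z$ of codimension two. Put $x=c_1(N)$. Then

$$\kappa\star(\alpha_1,\alpha_s)=(i_*(\kappa x\alpha_s),\ \kappa\alpha_1|_Z).$$

For the trivial line bundle, $\widetilde{\operatorname{ch}}=(\hat A(M),\ \hat A(Z)/(2\cosh\frac x2))$. Summing the exponential gives the twisted and untwisted traces of $1$ in the deformation of $C^\infty(M)^{\mathbb Z_2}$:

$$\operatorname{Tr}_{\rm tw}(1)=\frac12\int_Ze^\theta\hat A(Z)\,\frac{\sinh((\kappa+\frac12)x)}{\sinh x},$$

$$\operatorname{Tr}_{\mathbf 1}(1)=\frac12\int_Me^\theta\hat A(M)+\frac12\int_Ze^\theta\hat A(Z)\,\frac{\cosh((\kappa+\frac12)x)-\cosh\frac x2}{\sinh x}.$$

The first trace is of the kind treated in [RT]. The second is the counterpart of the trace for which [RT] give no index formula.
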